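\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OPT}{\mathrm{OPT}^{\mathrm{avg}}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\key}{key}
\DeclareMathOperator{\KL}{KL}

\title{Instance-Specific Lower Bounds in Ben-Or's Model\\ and Instance-Optimal Convex Hulls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a lower bound for algebraic decision trees that applies to \emph{every individual input set}. Label the points of $\R^d$ arbitrarily, and let $S$ be any set of $n$ points. A tree of degree $D$ that finds the labels of its input points makes $\Omega(n\HH)-O(n\log 2D)$ tests on a random permutation of $S$. Here $\HH$ is the least entropy of a partition of $S$ by monochromatic semialgebraic sets of complexity $(2D)^{O(1)}$. A test may involve all $n$ points, and nothing is assumed about the precision or the separation of the input. We prove a related bound for algebraic computation trees.

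As a consequence, a single randomized algorithm for 2-d and 3-d convex hulls is instance-optimal, in the order-oblivious and random-order settings, against algebraic decision trees of every fixed degree. Afshani, Barbay and Chan proved such a result for multilinear tests with a constant number of arguments, and asked about tests of arbitrary fixed degree. We remove both restrictions. We do the same for their off-line reporting problems.

The main tool is a product theorem: if a semialgebraic subset of $(\R^d)^n$ has singly exponential B\'ezout number and at least exponentially small product measure, then one of its $n$ projections contains a large set whose complexity does not depend on $n$.
\end{abstract}

\section{Introduction}

\paragraph{Instance optimality: the model.}
Afshani, Barbay and Chan~\cite{ABC} showed that one convex hull algorithm can compete, on each point set, with algorithms tailored to that set, provided that the input order is worst-case or random. Their competitors may only test multilinear functions of $O(1)$ input points. Worst-case lower bounds in computational geometry are normally proved, following Ben-Or~\cite{BenOr}, against the following much larger class.

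\begin{definition}
An \emph{algebraic decision tree of degree $D$} branches on the signs of arbitrary real polynomials of degree at most $D$ in the $dn$ input coordinates. It is \emph{correct} if it gives a correct output on every sequence of $n$ points. For a set $S$ of $n$ points, $\OPT_D(S)$ is $n$ plus the minimum, over correct trees of degree $D$, of the average number of tests over the $n!$ permutations of $S$.
\end{definition}

The term $n$ pays for reading the input. A lower bound on the average also holds for the worst permutation, and for zero-error randomized trees. Throughout, $d$ is fixed and $\log$ has base~2.

Two things change in this model. First, the triangle-based entropy of~\cite{ABC} ceases to be a lower bound, since a competitor can discard points using a disk. This is pointed out in~\cite{ABC}, where the extension to tests of fixed degree is posed as an open problem. Second, a test is no longer an operation on a few points. For example, the one test $\sum_i f(x_i)^2<\beta$ can certify that all $n$ points lie near the curve $f=0$. An adversary who reveals a few bits about each argument of a test is then of no use. Counting components does not help either, since it concerns all inputs at once. Indeed, the authors of~\cite{ABC} remark that topological methods do not appear to yield bounds for specific instances.

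\paragraph{Our main results.}
A semialgebraic set has \emph{complexity at most $B$} if it is a Boolean combination of sign conditions on at most $B$ polynomials of degree at most $B$. The complexity of a function is that of its graph. A \emph{labeling} is any map $\MM$ with domain $\R^d$, and a set is \emph{monochromatic} if $\MM$ is constant on it. The \emph{labeling problem} is to output $\MM(x_1),\dots,\MM(x_n)$.

The entropy of a partition of $S$ into parts $S_1,S_2,\dots$ is $\sum_l(|S_l|/n)\log(n/|S_l|)$. For $B\ge2$, let $\HH_B(S,\MM)$ be the least entropy of a partition in which each part is contained in a monochromatic set of complexity at most $B$.

\begin{theorem}\label{thm:adt}
For every labeling $\MM$ and every set $S$ of $n$ points in $\R^d$, a degree-$D$ tree for the labeling problem makes on average
\[
\Omega\bigl(n\HH_B(S,\MM)\bigr)-O(n\log 2D)
\]
tests on the permutations of $S$, where $B=(2D)^{O(1)}$. All constants depend only on $d$.
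\end{theorem}

This is a direct-sum theorem: tests that mix many points cannot beat a bound defined by cells for one point. In the special case where the input points lie in distinct components of the label classes, $\HH_B\ge\log n-O(\log B)$, and we recover the usual $\Omega(n\log n)$ bound for fixed $D$. But the theorem also applies when all the points lie in one convex region with one label. This gives our answer to the open problem.

\begin{theorem}\label{thm:hull}
For $d\in\{2,3\}$ there is a Las Vegas real-RAM convex hull algorithm with the following property. For every $D$, every set $S$ in general position, and every input order, its expected running time is $O(\OPT_D(S))$. The constant depends only on $D$.
\end{theorem}

General position means only that no $d+1$ points lie on a hyperplane. The output is the list of facets, given by input indices. No witnesses are required for interior points.

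\paragraph{Techniques.}
We study the set $W\subseteq(\R^d)^n$ of inputs that reach one leaf. If there are no large monochromatic cells, a typical input point has a \emph{twin}: a point with another label that cheap tests on a single point cannot tell apart from it. We show that almost all the points can be moved to their twins simultaneously without leaving $W$, which is absurd.

The points are moved one dimension at a time, by minimizing a sum of penalties over $W$. If many points get stuck, then these points and their Lagrange multipliers lie on a variety of large codimension. We scale the penalties at random, and use polynomial partitioning~\cite{GK} to show that this is too unlikely. The delicate step is to design penalties for inputs that involve arbitrarily many different scales. The two regimes in that step resemble those in preparation theorems~\cite{LR,BN}, and our choice of coordinates uses a quantitative form of the argument behind Abhyankar's inequality for valuations.

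The algorithm uses partition trees, as in~\cite{ABC}, but with curved cells. We avoid testing whether such a cell lies inside the unknown hull by refining cells lazily during gift wrapping.

\paragraph{Other results.}
An \emph{algebraic computation tree}~\cite{BenOr} pays one unit for each arithmetic operation, square root and comparison, and may use arbitrary real constants. It can reach degree $r$ in $O(\log r)$ steps, so here the complexity of the cells grows with the bound.

\begin{theorem}\label{thm:act}
Let $Q\subseteq S$ have $m$ points and let $r\ge2$. Suppose that every monochromatic set of complexity at most $r$ contains at most $m/r$ points of $Q$. Then every algebraic computation tree for the labeling problem has average cost $\Omega(m\log r)-O(m)$ on the permutations of $S$.
\end{theorem}

Both lower bounds also hold for nondeterministic trees. In Section~\ref{sec:other} we obtain instance-optimal algorithms for off-line halfspace, dominance and orthogonal range reporting, orthogonal segment intersection, and bichromatic close pairs.

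\paragraph{Related work.}
Van der Hoog, Rotenberg and Rutschmann~\cite{HRR} reproved the planar result of~\cite{ABC} in more general models, by counting outputs that include witnesses for the interior points. Sensitivity to the input order was added in~\cite{EGIT,HRR2}. For a \emph{single} query point, Bose et al.~\cite{Bose} obtained distribution-optimal search against trees of fixed degree by linearization. Density theorems for semialgebraic hypergraphs~\cite{FPS,TY} find large boxes in dense subsets of $(\R^d)^n$, with constants that depend on $n$. We need constants that do not. Yao~\cite{Yao} adapted Ben-Or's method to integer inputs, in the worst case.

\section{Warm-Up: A Single Leaf}

Call $W\subseteq(\R^d)^n$ \emph{uniform} if each of its $n$ projections to $\R^d$ is monochromatic. Every leaf of a tree for the labeling problem is uniform.

Suppose that $d=1$, that $W$ is defined by $kn$ tests of constant degree, and that $\mu^n(W)\ge2^{-kn}$ for a probability measure $\mu$ on $\R$, where $k\ge1$. By the Milnor--Thom bound, $W$ has $2^{O(kn)}$ components, so one of them has measure $2^{-O(kn)}$. Its projections are intervals. Hence some monochromatic interval has measure $2^{-O(k)}$.

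For $d\ge2$ a projection is no longer simple merely because it is connected. It may have complexity exponential in $n$. We will show that the conclusion survives. The next definition covers the leaves of both kinds of trees.

\begin{definition}
A \emph{system} is a list of sign conditions ($<$, $=$ or $>$) on polynomials in variables $v_1,\dots,v_N$. Let $D_a$ be the largest total degree of a polynomial that involves $v_a$, or $1$ if there is none. The \emph{weight} of the system is $\prod_a2D_a$. A subset of the polynomials is \emph{matchable} if one can pick a different variable from each of them.

A set $W\subseteq(\R^d)^n$ is \emph{$(\Delta,k)$-tame} if it is a union of at most $2^{kn}$ coordinate projections of solution sets of systems, each with degree at most $\Delta$, weight at most $\Delta^n$, and at most $2^{kn}$ matchable subsets.
\end{definition}

\begin{theorem}[Product theorem]\label{thm:product}
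For every $d$ there is a constant $c$ with the following property. Let $2\le\Delta\le2^k$, let $W\subseteq(\R^d)^n$ be $(\Delta,k)$-tame and uniform, and let $\mu$ be a finitely supported probability measure with $\mu^n(W)\ge2^{-kn}$. Then some monochromatic set of complexity at most $\Delta^c$ has $\mu$-measure at least $2^{-ck}$.
\end{theorem}

We use the following standard facts in a fixed dimension $e$. See~\cite{BPR} for the first two.
\begin{enumerate}
\item[(F1)] A set defined from $B$ sets of complexity $B$, by a prenex formula with $O(1)$ variables, has complexity $B^{O(1)}$.
\item[(F2)] For $s$ polynomials of degree at most $B$, the \emph{cylindrical decomposition} partitions $\R^e$ into $(sB)^{O(1)}$ connected cells, each of complexity $B^{O(1)}$, on which all the signs are constant. On a cell, each coordinate is either a function of the preceding ones or is \emph{free}, that is, ranges over an open interval that depends on them. The dimension of the cell is the number of free coordinates.
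\item[(F3)] For a finite Borel measure on $\R^e$ and an integer $B\ge1$, there is a nonzero \emph{partitioning polynomial} of degree at most $B$. The complement of its zero set has $O(B^e)$ components, each with an $O(B^{-e})$ fraction of the mass~\cite{GK}.
\end{enumerate}
We also need a bound in the style of Barone and Basu~\cite{BB}, for equations of unequal degrees and an unbounded number of variables.

\begin{lemma}\label{lem:comp}
Let $V=\{g_1=\dots=g_c=0\}\subseteq\R^N$, where the gradients of the $g_j$ are independent at every point of $V$. Let the $g_j$ and $P_1,\dots,P_s$ have degree at most $B$. Then $V\setminus\bigcup_i\{P_i=0\}$ has at most $2^{N+s}(2B)^{N-c}\prod_j\deg g_j$ components.
\end{lemma}
\begin{proof}
For small generic $\beta_i>0$, every component meets $\{P_i^2\ge\beta_i\ \forall i\}$ in a nonempty closed set, and each $V_I=V\cap\{P_i^2=\beta_i\ \forall i\in I\}$ is cut out transversally. The squared distance to a generic point attains its minimum on each of these closed sets, at a nondegenerate critical point on some $V_I$.

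Such a point gives an isolated complex solution of the Lagrange system. That system has $c'=c+|I|$ equations in $v$ alone, and $N$ equations of degree at most $2B$ in $v$ and $1$ in the $c'$ multipliers. By the bihomogeneous B\'ezout theorem~\cite{MS}, it has at most $\binom N{c'}(2B)^{N-c'}(2B)^{|I|}\prod_j\deg g_j$ isolated solutions. Now sum over $I$.
\end{proof}

In particular, in fixed dimension $e$, the zero set of a nonzero polynomial $P$ of degree $q\le B/2$ meets $O(qB^{e-1})$ of the components in (F3). To see this, take $V=\{P^2=\beta\}$ for a small generic $\beta$.

\section{The Product Theorem}

\subsection{Conventions}

We argue by contradiction and treat a whole sequence of potential counterexamples at once. In this section every object has a hidden index $\iota=1,2,\dots$. This includes the numbers $n,\Delta,k$, with $2\le\Delta\le2^k$, and a finite probability space $(\Omega,\nu)$. A \emph{constant} is independent of $\iota$, and $O(\cdot)$ hides constants.

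We take all limits along a fixed nonprincipal ultrafilter and write $\Pr[E]=\lim\nu(E)$. The words \emph{null} and \emph{almost surely} refer to $\Pr$. Statements need only hold for \emph{most} $\iota$, that is, on a set in the ultrafilter.

We will \emph{diagonalize} twice. If each of the statements $\Pi_1,\Pi_2,\dots$ holds for most $\iota$, let $j(\iota)$ be the largest $j\le\iota$ such that $\Pi_1,\dots,\Pi_j$ hold at $\iota$. Then $j(\iota)\to\infty$.

\begin{definition}
A random object on $\Omega$ is \emph{few-valued} if it takes $2^{O(k)}$ values. A \emph{simple} set or function is a few-valued random semialgebraic set or function of complexity $\Delta^{O(1)}$. Given a random point $x$, a random variable is \emph{$x$-simple} if it is the value at $x$ of a simple function. It is an \emph{$x$-logarithm} if its exponential is $x$-simple.

A \emph{$C$-family} is a nonrandom collection of at most $2^{Ck}$ sets, functions or nonzero polynomials, of complexity or degree at most $\Delta^C$.
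\end{definition}

A simple object may depend on $\omega\in\Omega$ in any way. Thus we can \emph{glue} simple objects, using one on an arbitrary event and another on its complement. The $x$-logarithms include all few-valued real variables. They are closed under sums, maxima, minima, and multiplication by rationals with numerator and denominator $\Delta^{O(1)}$.

\subsection{Cells that are rarely split}

A set \emph{splits} $\sigma$ if it contains some but not all points of $\sigma$.

\begin{lemma}\label{lem:cell}
Let $x$ be a random point in $\R^e$ and let $C,\eps>0$ be constants. There is a simple set $\sigma\ni x$ such that, for every $C$-family of sets, the event that some member splits $\sigma$ has $\nu$-measure at most $\eps$.
\end{lemma}
\begin{proof}
We use induction on $e$, the case $e=0$ being trivial. For a large constant $C'$, put $B=\lceil\Delta^{C'}\rceil$ and $R=\lceil C'k/\log\Delta\rceil$. Apply (F3) to the distribution of $x$, and recurse on the mass in each component, to depth $R$. This uses $2^{O(k)}$ polynomials. Let $\tau$ be the cell containing $x$ in their common cylindrical decomposition. It is a simple set.

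If $\tau$ is open, put $\sigma=\tau$. Then $\sigma$ lies inside all $R$ components on the path of $x$. The zero set of a nonzero polynomial of degree at most $\Delta^C$ meets all the components on at most $O(\Delta^CB^{e-1})^R$ paths, and each path has mass at most $O(B^{-e})^R$. The total is at most $\Delta^{-R}\le2^{-C'k}$. A $C$-family involves at most $2^{2Ck}$ polynomials, so this case contributes at most $\eps/2$.

If $\tau$ is not open, there is a coordinate projection $\pi$ to $\R^{e-1}$ that is injective on $\tau$. The sets $\pi(A\cap\tau)$, with $A$ in a $C$-family and $\tau$ ranging over its values, form a $C''$-family, where $C''$ does not depend on the family. Let $\sigma'$ be given by induction for $\pi(x)$, $C''$ and $\eps/2$, and put $\sigma=\tau\cap\pi^{-1}(\sigma')$.
\end{proof}

\begin{corollary}\label{cor:interval}
Let $u$ be a random point, $X$ a real random variable, and $C,\eps>0$ constants. There are $u$-simple $X^-,X^+$ such that at each $\omega$, either $X^-=X=X^+$ or $X^-<X<X^+$. For every $C$-family of functions, the probability that one of their values at $u$ lies in $(X^-,X^+)$ is at most $\eps$. If $X$ is positive, so is $X^-$.
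\end{corollary}
\begin{proof}
Apply the lemma to $(u,X)$, with a constant large enough for the sets $\{(u',x):x>a(u')\}$, where $a$ ranges over a $C$-family. Take the ends of the component containing $X$ in the fiber of $\sigma$ over $u$. They are $u$-simple by (F2). Since $\Omega$ is finite, we can clip them by nonrandom bounds to make them finite, and positive if required. If one end equals $X$, use it for both.
\end{proof}

\subsection{Choosing coordinates}

We will move points along the last coordinate $y$ while the others, $u$, stay fixed. A function of $u$ that imitates the \emph{logarithm} of a function of $(u,y)$ would obstruct our penalties. Part (ii) below rules this out, unless the logarithm is already accounted for by $u$.

\begin{lemma}\label{lem:coord}
Let $z$ be a random point in $\R^d$, $d\ge1$, and let $\eps>0$. There are a simple set $U\ni z$, a simple injection $\chi:U\to\R^{d-1}\times\R$, and an event $Z$ with the following properties. Writing $(u,y)=\chi(z)$, we have $y=0$ on $Z$, and:
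\begin{enumerate}
\item[(i)] Every simple set of dimension less than $d$ contains $(u,y)$ with probability at most $\eps$ outside $Z$.
\item[(ii)] For every $z$-logarithm $m$ and every $u$-simple $c>0$, there is a $u$-logarithm $X$ such that
\begin{equation}\label{eq:between}
\tfrac12\min(c,m)\le X\le2\max(c,m)
\end{equation}
holds on $\{m\ge1\}\setminus Z$, except with probability $(d+1)\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
We begin with a relation among logarithms. Any $e+1$ functions of complexity $\Delta^{O(1)}$ on $\R^e$ satisfy a nonzero polynomial equation of degree $\Delta^{O(1)}$, by (F1). Where the functions are positive, two nonzero terms of this equation are within a factor $\Delta^{O(1)}$ in absolute value. Hence any $e+1$ $x$-logarithms $X_j$, for $x\in\R^e$, satisfy
\begin{equation}\label{eq:relation}
\Bigl|\sum_j\alpha_jX_j-\kappa\Bigr|=O(k),
\end{equation}
where $\kappa$ is few-valued and the $\alpha_j$ are random integers of absolute value $\Delta^{O(1)}$, not all zero.

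A \emph{chain of length $r$} on an event $E$ is a list of $z$-logarithms $X_1,\dots,X_r$, all at least $1$ on $E$, such that each of the following holds almost surely on $E$:
\begin{itemize}
\item $\kappa\notin[X_j/2,2X_j]$, for any given $j$ and few-valued $\kappa$;
\item $X_j>\Delta^CX_{j+1}$, for any given $j<r$ and constant $C$.
\end{itemize}
The first condition, applied to powers of two, gives $X_j>2^{Ck}$ almost surely on $E$, for each $C$. An event with a chain of length $d+1$ is null. Indeed, the first nonzero term in \eqref{eq:relation} dominates the others, so that $X_j$ is within a factor $2$ of $|\kappa/\alpha_j|$.

By gluing, the events that have a chain of length $r$ are closed under union. For $1\le r\le d$, choose such an event $E_r$ with probability within $\eps$ of the supremum. Let $r(\omega)$ be the largest $r$ with $\omega\in E_r$, or $0$ if there is none. Below, $X_1,\dots,X_r$ is the chain of $E_{r(\omega)}$.

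Similarly, choose a simple set of dimension less than $d$ that contains $z$ with probability within $\eps$ of the supremum. Let $Z$ be the event that it does. On $Z$, let $U$ be the cylindrical cell of this set that contains $z$, and let $\chi$ list its free coordinates, padded with zeros.

Outside $Z$, put $r'=\min(r,d-1)$, and let $f$ be a simple map with $f(z)=(e^{X_1},\dots,e^{X_{r'}})$. Take the cylindrical cell of the graph $\{(f(x),x)\}$ that contains $(f(z),z)$. Let $U$ be its projection to $x$, and again let $\chi$ list its free coordinates, padded with zeros. At most $d-1$ of these are coordinates of $f$, they come first, and they determine $f$. So $X_1,\dots,X_{r'}$ are $u$-logarithms. Part (i) holds because $\chi^{-1}$ does not increase dimension.

For (ii), consider the events \eqref{eq:between} as $X$ ranges over the $u$-logarithms. They are closed under union. Let $\beta$ be the supremum of their probabilities, and take an increasing sequence $F_j$ of them with $\Pr[F_j]\to\beta$. Diagonalizing the statements $\nu(F_j)\le\beta+1/j$ gives an event $F$ of probability $\beta$ that contains each event \eqref{eq:between} up to a null event. It suffices to show that $E=\{m\ge1\}\setminus(Z\cup F)$ has probability at most $d\eps$.

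On $E$, any given $u$-logarithm almost surely avoids the interval \eqref{eq:between}, which contains $[m/2,2m]$. This applies to few-valued variables. It also applies to $2^lX_j$ for $j\le r'$ and any random integer $l=O(\log\Delta)$ of either sign. Hence $m$ can be inserted into $X_1,\dots,X_{r'}$ to make a longer chain. For each $r<d$, the event $E\cap\{r(\omega)=r\}$ therefore has a chain of length $r+1$. It is disjoint from $E_{r+1}$, so its probability is at most $\eps$.

It remains to show that $E\cap\{r(\omega)=d\}$ is null. If $d=1$, then $c$ is few-valued and we may take $X=c$. Let $d\ge2$. Where $m>X_{d-1}$ we have a chain of length $d+1$, so that part is null. Elsewhere $1<c<X_{d-1}$ almost surely, since $1$ and $X_{d-1}$ both avoid \eqref{eq:between}. Apply \eqref{eq:relation} to the $d$ $u$-logarithms $X_1,\dots,X_{d-1},\ln c$. If some $X_j$ has a nonzero coefficient, then the first such term dominates, which is impossible as before. Otherwise $\ln c$ is within $O(k)$ of a few-valued variable. Rounding the difference gives a few-valued variable within a factor $2$ of $c$. It satisfies \eqref{eq:between}, so this part is null too.
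\end{proof}

\subsection{Penalties}

Next we enclose $y$ in an interval and define the slope $g$ of a penalty. Property (a) will keep most points from escaping the interval by much. Property (b) says that the graph of a randomly scaled $g$ avoids hypersurfaces of low degree.

\begin{lemma}\label{lem:penalty}
Let $1/\eps\ge2$ be an integer, let $(u,y)$ be given by Lemma~\ref{lem:coord}, and let $C$ be a constant. There are $u$-simple $y^-\le y\le y^+$ and, for each $\omega$ with $y^-<y^+$, a compact interval $J\supset[y^-,y^+]$ and a continuous function $g:J\to(0,\infty)$, such that:
\begin{enumerate}
\item[(a)] The integral of $g$ is at most $2$ over $[y^-,y^+]$, and at least $1/(2\eps)$ over each of the two remaining pieces of $J$.
\item[(b)] Let $\theta$ be uniform in $[1,2]$ and independent of $\omega$, and put
\[
\Gamma^\pm=\{(u,\eta,\pm\theta g(\eta)):\eta\in J\}\subset\R^{d+1}.
\]
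For every $C$-family $\PP$ of polynomials, the probability that $y^-<y^+$ and some $P\in\PP$ has a zero on $\Gamma^+\cup\Gamma^-$ is $O(\eps)$, with a constant depending only on $d$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $C\ge1$. Put $q=\lfloor\Delta^C\rfloor$, $K=2^{C'k}$ and $\delta=1/K$, where $C'$ is large in terms of $C$ and $\eps$. We apply Corollary~\ref{cor:interval} three times, to avoid certain functions derived from $\PP$. Each time these form a $C''$-family with $C''$ independent of $\PP$. Thus the construction itself does not depend on $\PP$. In checking (b), we discard the exceptional event of each application.

On $Z$ put $y^-=y^+=0$. Outside $Z$ we may assume, by Lemma~\ref{lem:coord}(i), that no $P(u,\cdot,\cdot)$ vanishes identically.

\emph{First interval.} View $wP(u,\eta,w)$ as a polynomial in $w$. Consider its coefficients, and the principal subresultant coefficients of its truncations with their derivatives. Which of these vanish determines its degree and its number of distinct complex roots~\cite{BPR}. Call $\eta\in\mathbb C$ \emph{singular} if it is a root of one of these polynomials that is not identically zero for the given $u$. By (F1) and (F2), the real parts of the singular values are given by $q^{O(1)}$ functions of $u$ of complexity $q^{O(1)}$.

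Choose an interval around $y$ that avoids these real parts. If it is a single point, put $y^-=y^+=y$. Otherwise let $\gamma$ be its end nearer to $y$. For $\eta$ on the same side of $\gamma$ as $y$, write $t=|\eta-\gamma|$, and put $t_0=|y-\gamma|$. The open complex disk of radius $t_0$ about $y$ has no singular value.

\emph{Second interval.} For each $P$ and each choice of signs, expand
\[
t^qP(u,\gamma\pm t,\pm\varphi/t)=\sum_aQ_a(\varphi)\,t^a=\sum_{a,b}c_{ab}\,t^a\varphi^b .
\]
The \emph{breakpoints} are the numbers $|c_{a'b'}/c_{ab}|^{1/(a-a')}$, for nonzero coefficients with $a\ne a'$. The \emph{radii} are the moduli of the nonzero complex roots of the nonzero $Q_a$.

Choose an interval $(t^-,t^+)$ around $t_0$, with $t^->0$, that avoids the breakpoints. If $t^-=t^+$, again put $y^-=y^+=y$. Otherwise let $L=\ln(t^+/t^-)$. Let $s=|\ln(t/t^\pm)|$ be the logarithmic distance from the end that is nearer to $t_0$ on this scale. Then $s\in(0,L)$ serves as a coordinate in place of $\eta$. Its value $m$ at $\eta=y$ is a $z$-logarithm, and $m\le L/2$. Whenever a value of $s$ is a $u$-logarithm, the corresponding $\eta$ is $u$-simple.

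\medskip\noindent\emph{Case 1: $m\le K$.}
Let $[y^-,y^+]$ correspond to an interval $j\delta\le s\le(j+1)\delta$ containing $m$. The integer $j$ is few-valued, so $y^\pm$ are $u$-simple. The length $\ell=y^+-y^-$ is $O(\delta t_0)$. Extend the interval by $\ell/(2\eps)$ on each side to get $J$, and put $g=1/\ell$. This gives (a).

On the disk of radius $t_0$, the distinct roots of $wP$ are holomorphic functions of $\eta$ that never meet. So the nonzero roots of $P$ are at most $q$ nonvanishing holomorphic functions $w(\eta)$. Each is constant or takes each value at most $q$ times. Hence the image of $\ln w$ contains no disk of radius greater than $\pi q$.

By Bloch's theorem, the image of a holomorphic $f$ on a disk of radius $\rho$ about $\eta$ contains a disk of radius $\Omega(\rho|f'(\eta)|)$. Therefore $|w'/w|=O(q/t_0)$ on $J$, and $\ln|w|$ varies by $O(q\delta/\eps)$ on $J$. The values of $\theta$ that violate (b) thus have total measure $O(2^{Ck}q^2\delta/\eps)\le\eps$.

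\medskip\noindent\emph{Case 2: $m>K$.}
Choose a third interval, $0<c^-\le m\le c^+$, that avoids the numbers $2^j/\rho$ for all radii $\rho$ and integers $|j|\le 8+2\log(1/\eps)$. Lemma~\ref{lem:coord}(ii), applied to $c^-$ and $c^+$, gives $u$-logarithms $X^-$ and $X^+$. Where it fails, make the \emph{default choice}: take nonrandom $y^\pm$ far apart, and any $J$ and $g$ satisfying (a). Elsewhere put $s_1=\max(K,X^-/2)$ and $s_2=\min(L/2,2X^+)$. These are $u$-logarithms with
\[
\max(K,c^-/4)\le s_1\le m\le s_2\le\min(L/2,4c^+).
\]
We now define a function $\psi(s)$ on an interval containing $[s_1,s_2]$.
\begin{itemize}
\item Suppose $c^+\le4c^-$, so that $m\le16s_1$. Replace $s_1,s_2$ by consecutive multiples of $\eps s_1$ with $s_1\le m<s_2$, and then cap $s_2$ at $L/2$. Now $K\le s_1\le m\le s_2\le(1+\eps)s_1$. Put
\[
\psi(s)=\frac1{\eps s_1}\qquad\text{on }[s_1/2,\,3s_2/2].
\]
\item Suppose $c^+>4c^-$. Put
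\[
\psi(s)=\frac{s_1}{s^2}+\frac1{s_2}+\frac{4\max(s-s_2,0)}{\eps s_2^2}\qquad\text{on }[\eps s_1,\,3s_2/2].
\]
\end{itemize}
Let $[y^-,y^+]$ correspond to $[s_1,s_2]$, let $J$ correspond to the domain of $\psi$, and put $g=\psi(s)/t$. Then $g\,|d\eta|=\psi\,|ds|$, and integration gives (a). In both subcases, writing $\varphi=\theta\psi(s)$, we have throughout $J$
\begin{equation}\label{eq:range}
\eps K\le s\le3L/4\qquad\text{and}\qquad s^{-2}\le\varphi\le1 .
\end{equation}

We may assume that $|\ln(\varphi/\rho)|\ge\delta$ on $J$ for all radii $\rho$. In the first subcase $\varphi$ is constant on $J$, so this excludes values of $\theta$ of measure $O(2^{Ck}q^2\delta)\le\eps$. In the second, $1/(4c^+)\le\varphi\le32/(\eps^2c^-)$. A radius within a factor $2$ of $\varphi$ would then put one of the numbers $2^j/\rho$ in $(c^-,c^+)$.

Factoring $Q_a$ now shows that $|Q_a(\varphi)|$ is within a factor $O(1/\delta)^q$ of $\max_b|c_{ab}|\varphi^b$. Suppose that $\sum_aQ_a(\varphi)t^a=0$ at a point of $J$. Then two nonzero terms of this sum are within a factor $2q$ in absolute value. So some breakpoint $t^*$ satisfies
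\[
|\ln(t/t^*)|\ \le\ q\,|\ln\varphi|+O(q\ln(1/\delta))\ \le\ 2q\ln s+O(qC'k).
\]
But $t^*\notin(t^-,t^+)$, so the left side is at least $\min(s,L-s)\ge s/3$, by \eqref{eq:range}. Since $s\ge\eps2^{C'k}$ and $q\le2^{Ck}$, this is impossible for large $C'$.
\end{proof}

\subsection{Moving the points}

Random points $p,z:\Omega\to\R^d$ are \emph{twins} if every simple set almost surely contains both or neither. We write $\KL$ for relative entropy, and use the standard inequality
\begin{equation}\label{eq:kl}
\alpha(E)\le\frac{\KL(\alpha\|\alpha')+1}{\log(1/\alpha'(E))}
\end{equation}
for probability measures $\alpha,\alpha'$ and an event $E$.

\begin{theorem}\label{thm:move}
Let $p,z$ be twins. Let $(\omega_1,\dots,\omega_n)$ be a random element of $\Omega^n$ whose marginals average to $\nu$, and whose relative entropy with respect to $\nu^n$ is $O(kn)$. Let $W$ be a $(\Delta^{O(1)},O(k))$-tame set that depends on this tuple, takes $2^{O(kn)}$ values, and always contains $(p(\omega_1),\dots,p(\omega_n))$. Then
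\[
\lim\ \Ex\Bigl[\min_{x\in W}\tfrac1n\,\bigl|\{i:x_i\ne z(\omega_i)\}\bigr|\Bigr]=0 .
\]
\end{theorem}
\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Fix $\eps$ with $1/\eps$ a large integer. We show that the limit is $O(\sqrt\eps)$, with a constant depending only on $d$.

Suppose that for each $i$ we add $O(1)$ variables, and require $O(1)$ variables to lie in a simple set evaluated at $\omega_i$. This multiplies the weights, the number of systems and the number of matchable subsets by $\Delta^{O(n)}$. It multiplies the number of values of $W$ by $2^{O(kn)}$. So such constraints, and projections, preserve our hypotheses on the size of $W$.

\emph{Step 1: coordinates.} Apply Lemma~\ref{lem:coord} to $z$. The event $p\notin U$ is null. Remove it from $Z$, and let $\chi$ be the identity of $\R^d$ there. Restrict each factor of $W$ to $U(\omega_i)$ and apply $\chi(\omega_i)$ to it. The map $\chi$ is injective and $\chi(p),\chi(z)$ are twins. So we may assume from now on that $z=(u,y)$. We write the $i$-th point of an element of $W$ as $(u_i,y_i)$.

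\emph{Step 2: penalties and partitions.} Let $C_0$ be a large constant, depending on $\eps$ and on the constants that now describe $W$ and the relative entropy. Put $B=\lceil\Delta^{C_0}\rceil$ and $R=\lceil k/\log\Delta\rceil$. Apply Lemma~\ref{lem:penalty}, with $C$ a sufficiently large multiple of $C_0$. The functions $y^\pm$ bound a simple set, the \emph{band}, which contains $z$. On the null event that it does not contain $p$, make the default choice, wide enough that it does. Where $y^-=y^+$, put $J=\{y\}$.

For each sign, build a tree of depth $R$ whose nodes are sets of pairs $(\omega,\theta)$. The root consists of all pairs with $y^-<y^+$. At a node, take a partitioning polynomial of degree at most $B$ for the points $(u,y,\pm\theta g(y))$. For each component, make a child from those pairs of the node whose entire curve $\Gamma^\pm$ lies in the component. A node of depth $R$ has measure at most $O(B^{-d-1})^R$.

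The polynomials of the two trees form a $C$-family $\PP$. Draw independent $\theta_1,\dots,\theta_n$ uniformly from $[1,2]$. Call $i$ \emph{cut} if a member of $\PP$ has a zero on a curve of $(\omega_i,\theta_i)$. By Lemma~\ref{lem:penalty}(b) and Markov's inequality, at most $\sqrt\eps\,n$ indices are cut, except with limiting probability $O(\sqrt\eps)$.

\emph{Step 3: the first $d-1$ coordinates.} Restrict each factor of $W$ to its band, and project to $(u_1,\dots,u_n)$. The projections of $p$ and $z$ are twins. By induction, with probability tending to $1$ there are a set $A$ of at least $(1-\eps)n$ indices and a point of $W$ such that
\[
u_i=u(\omega_i)\quad\text{and}\quad y^-(\omega_i)\le y_i\le y^+(\omega_i)\qquad(i\in A).
\]
For each such tuple fix $A$, a system of $W$, and a solution $v^0$ that projects to this point.

\emph{Step 4: minimization.} There are finitely many $v^0$. So we can replace each system by weak inequalities $f_j\ge0$ that define a compact subset of its solution set containing all its $v^0$. To do so, tighten the strict inequalities slightly, write each equation as two inequalities, and add a large box. The weight is unchanged. The number $N$ of variables satisfies $2^N\le\Delta^{O(n)}$, so there are still $2^{O(kn)}$ matchable subsets.

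Next relax the inequalities to $f_j+\beta_j\ge0$, for tiny generic $\beta_j>0$. By compactness and the finiteness of $\Omega^n$, this does not change the largest number of equalities $(u_i,y_i)=z(\omega_i)$ that a solution can satisfy. It suffices to bound that number for the relaxed system.

Call a variable \emph{auxiliary} unless it is a coordinate of $(u_i,y_i)$ for some $i\in A$. Give the variables generic coefficients $\tau_a$, so small that $\sum_a|\tau_av_a|\le1/2$ on the relaxed box. Over the relaxed solutions with $u_i=u(\omega_i)$ and $y_i\in J(\omega_i)$ for all $i\in A$, minimize
\[
\sum_{i\in A}\theta_i\,\Bigl|\int_{y(\omega_i)}^{y_i}g_{\omega_i}(\eta)\,d\eta\Bigr|\ +\sum_{a\text{ auxiliary}}\tau_av_a .
\]
Comparison with $v^0$ shows that the first sum is at most $4n+1$ at a minimizer. By Lemma~\ref{lem:penalty}(a), at most $10\eps n$ indices have $y_i\ne y(\omega_i)$ with $y_i$ at an end of $J(\omega_i)$.

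Call $i\in A$ \emph{stuck} if $y_i\ne y(\omega_i)$ and $y_i$ is interior to $J(\omega_i)$. Let $G$ be the set of uncut stuck indices, and $G'$ the set of cut stuck indices. It remains to prove that
\begin{equation}\label{eq:stuck}
|G|-|G'|\ge\sqrt\eps\,n
\end{equation}
has probability at most $\eps$.

\emph{Step 5: the Lagrange variety.} Freeze the $u_i$ for $i\in A$, and the $y_i$ for $i\in A$ that are not stuck. The frozen values come from a finite set that does not depend on the $\beta_j$ or $\tau_a$. By Sard's theorem, the set $I$ of tight constraints therefore has independent gradients in the remaining variables. In particular $I$ is matchable, and there are multipliers $\lambda_j$ such that
\begin{equation}\label{eq:lagrange}
f_j=-\beta_j\ \ (j\in I),\qquad
\sum_{j\in I}\lambda_j\frac{\partial f_j}{\partial v_a}=\tau_a\ \ (a\text{ auxiliary}),\qquad
\sum_{j\in I}\lambda_j\frac{\partial f_j}{\partial y_i}=w_i\ \ (i\in G),
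\end{equation}
with $w_i=\pm\theta_ig_{\omega_i}(y_i)$. Thus $(u_i,y_i,w_i)$ lies on the curve $\Gamma^\pm$ of $(\omega_i,\theta_i)$, for each $i\in G$.

A \emph{record} specifies the system, the set $I$, and the status of each index: outside $A$, on target, at the left or right end, in $G'$, or in $G$ with a given sign. There are $2^{O(kn)}$ records.

Fix a record and the $\omega_i$ for $i\notin G$. Regard \eqref{eq:lagrange} as equations in $(u_i,y_i,w_i)_{i\in G}$, $(y_i)_{i\in G'}$, the auxiliary variables and the multipliers. They define a variety $\Lambda$ that does not depend on $(\omega_i,\theta_i)_{i\in G}$. By Sard's theorem again, the generic $\beta$ and $\tau$ make the gradients of these equations independent on $\Lambda$. Counting variables and equations gives
\[
\dim\Lambda=d\,|G|+|G'|
\]
if $\Lambda$ is nonempty. There are at most $3N$ variables, and the product of the degrees is at most the square of the weight. By Lemma~\ref{lem:comp}, removing $n$ hypersurfaces of degree at most $B$ from $\Lambda$ leaves at most $\Delta^{O(n)}B^{d|G|+|G'|}$ components. Here and below, the hidden constants do not depend on $C_0$.

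\emph{Step 6: counting.} Consider the tuples $(\omega_i,\theta_i)_{i\in G}$ of uncut pairs for which some point of $\Lambda$ has $(u_i,y_i,w_i)$ on the prescribed curve for every $i\in G$. Each curve is connected, so each pair descends to depth $R$ in its tree. Given the nodes at one depth, remove from $\Lambda$ the zero sets of their polynomials, evaluated at the respective $(u_i,y_i,w_i)$. The component that contains the point determines all the nodes at the next depth. Hence these tuples have product measure at most
\[
\Bigl(\Delta^{O(n)}B^{d|G|+|G'|}\cdot O(B^{-d-1})^{|G|}\Bigr)^R\le\Bigl(\Delta^{O(n)}B^{|G'|-|G|}\Bigr)^R .
\]
Integrate over the pairs with $i\notin G$, and sum over the records that satisfy \eqref{eq:stuck}. For large $C_0$, the event \eqref{eq:stuck} lies in a set of product measure at most $2^{-C_0\sqrt\eps\,kn/2}$. By \eqref{eq:kl}, its actual probability is $O(1/(C_0\sqrt\eps))\le\eps$.
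\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Suppose that the theorem fails for $c=\iota$, for every $\iota$. Let $\Omega$ be the support of $\mu$, and let $p$ be its inclusion in $\R^d$. Draw $(\omega_1,\dots,\omega_n)$ from the distribution $\alpha$ obtained by conditioning $\mu^n$ on $W$, and let $\nu$ be the average marginal. Then
\[
\KL(\alpha\|\nu^n)+n\KL(\nu\|\mu)=\KL(\alpha\|\mu^n)\le kn .
\]

Let $\sigma_j\ni p$ be given by Lemma~\ref{lem:cell} with $C=j$ and $\eps=1/j$. For fixed $j$ and large $\iota$, each monochromatic value of $\sigma_j$ has $\mu$-measure less than $2^{-\iota k}$. There are $2^{O(k)}$ values. By \eqref{eq:kl}, the event that $\sigma_j$ is monochromatic is null.

Diagonalize the statements that this event has $\nu$-measure at most $1/j$. We obtain $\sigma=\sigma_{j(\iota)}\ni p$, which is almost surely not monochromatic. Any given simple set almost surely does not split $\sigma$, because its values form a $C$-family for some constant $C$.

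Choose $z\in\sigma$ with $\MM(z)\ne\MM(p)$ where possible, and put $z=p$ elsewhere. Then $p$ and $z$ are twins. By Theorem~\ref{thm:move}, for some $\iota$, some tuple and some $i$, there is an $x\in W$ with $x_i=z(\omega_i)$ and $\MM(z(\omega_i))\ne\MM(p(\omega_i))$. This contradicts the uniformity of $W$.
\end{proof}

\section{From Leaves to Trees}

Both proofs in this section use only one property of the tree: the leaves reached by permutations of $S$ are uniform.

\begin{proof}[Proof of Theorem~\ref{thm:adt}]
Put $\Delta=(2D)^{2d}$ and $B=\Delta^c$. Partition $S$ greedily, each time removing as many points as fit in a monochromatic set of complexity at most $B$. List the points in order of removal.

Let $C_1$ be the first half of the list (rounded up), $C_2$ the first half of the rest, and so on. Put $n_j=|C_j|$. Then $\sum_{i>j}n_i\le n_j\le3n_{j+1}$ for all but the last class, which is a single point. Also $\sum_jn_j\log(n/n_j)=O(n)$.

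Let $n2^{-\ell_j}$ be the size of the greedy part that contains the first point of $C_j$. No monochromatic set of complexity at most $B$ contains more than $n2^{-\ell_j}$ points of $C_j$. Since the parts have nonincreasing sizes,
\begin{equation}\label{eq:greedy}
n\HH_B(S,\MM)\le4\sum_jn_j\ell_j .
\end{equation}

Generate a random permutation by first choosing the assignment $\Pi$ of positions to classes, and then the order $\pi_j$ within each class. Let $Y$ be the leaf reached, $T_Y$ its depth, and $T=\Ex[T_Y]$. In the system of $Y$, substitute the actual points of $C_1,\dots,C_{j-1}$, and project the solution set onto the positions of $C_j$. This gives a uniform set $W_j\subseteq(\R^d)^{n_j}$, determined by $Y$, $\Pi$ and $\pi_{<j}$.

Let $2^{-X_j}$ be the fraction of the orders of $C_j$ that lie in $W_j$. The actual order $\pi_j$ is one of them. So the chain rule and Shannon's coding bound give
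\[
\sum_j\Ex[X_j]\le\sum_jI(\pi_j;Y\mid\Pi,\pi_{<j})\le H(Y)\le T\log3 .
\]

For $\mu$ uniform on $C_j$, we have $\mu^{n_j}(W_j)\ge2^{-X_j}n_j!/n_j^{n_j}\ge2^{-X_j}e^{-n_j}$. The system has at most $2dn_j$ variables. Its weight is therefore at most $\Delta^{n_j}$, and it has at most $\binom{T_Y+2dn_j}{2dn_j}$ matchable subsets. Theorem~\ref{thm:product} applies with
\[
k=O\bigl(\log2D+X_j/n_j+\log(1+T_Y/n_j)\bigr),
\]
and yields $2^{-ck}\le(n/n_j)2^{-\ell_j}$. Since $\log(1+T_Y/n_j)\le\log(n/n_j)+O(T_Y/n)$, we obtain
\[
n_j\ell_j=O\bigl(n_j\log2D+n_j\log(n/n_j)+X_j+n_jT_Y/n\bigr).
\]
Sum over $j$ and take expectations. By \eqref{eq:greedy}, $n\HH_B(S,\MM)=O(T+n\log2D)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:act}]
Let $T$ be the average cost. Fix the positions of the points of $S\setminus Q$ so that the conditional average is at most $T$. At least half of the orders of $Q$ cost at most $2T$. So some leaf of depth at most $2T$ receives at least a $3^{-2T}/2$ fraction of them.

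Introducing $O(1)$ variables for each operation describes this leaf by $O(T)$ conditions of degree at most $2$ in $O(m+T)$ variables. Apply Theorem~\ref{thm:product} with $\mu$ uniform on $Q$, $k=O(1+T/m)$ and $\Delta=2^k$. The hypothesis on $Q$ forces $r\le2^{ck}$.
\end{proof}

\begin{remark}
Suppose that a tree may guess bits at unit cost and may reject, but never outputs a wrong answer. Assign to each permutation its cheapest successful path. Both proofs go through unchanged. In~\cite{ABC}, a nondeterministic bound is obtained for 2-d maxima in the comparison model.
\end{remark}

\section{Convex Hull}

Let $d\in\{2,3\}$, and let $S$ be in general position with $h$ hull vertices. In this section $B$ and $D$ are constants.

\begin{definition}
A set is \emph{safe} if its closure lies in $\conv S$ and contains no hull vertex. Let $\HH_B(S)$ be the least entropy of a partition of $S$ in which each hull vertex is a singleton and every other part is contained in a safe set of complexity at most $B$.
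\end{definition}

\subsection{Lower bound}

\begin{theorem}\label{thm:hull-lb}
For every $D$ there is a $B$ such that $\OPT_D(S)=\Omega(n(\HH_B(S)+1))$ for all $S$.
\end{theorem}
\begin{proof}
Let $V$ be the set of hull vertices. The output determines their positions in the input up to a combinatorial automorphism of the hull. There are $O(h)$ automorphisms, since each is determined by the image of one flag. Hence the average number of tests is $\Omega(h\log n)-O(n)$, which accounts for the singletons.

Now fix the positions and the values of the vertices. Label a point by whether it lies in $\conv V$. A leaf reached by a permutation of $S$ declares $V$ to be the vertex set. All other points of any input at that leaf therefore lie in $\conv V$, so the leaf is uniform. The proof of Theorem~\ref{thm:adt} bounds the entropy of a partition of $S\setminus V$ by sets $\Sigma\subseteq\conv V$ of constant complexity. Passing from $n-h$ to $n$ in the entropy adds only $(n-h)\log(n/(n-h))=O(n)$.

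It remains to make each $\Sigma$ safe. A hull vertex in the closure $\overline\Sigma$ is the unique maximizer over $\overline\Sigma$ for an open set of directions. The points with this property form a countable set, which has constant complexity by (F1). So there are $O(1)$ of them. Remove from $\Sigma$ a small ball around each such vertex.
\end{proof}

The same labeling shows that Theorem~\ref{thm:act} holds for the convex hull problem, with $Q$ a set of interior points and with subsets of $\conv S$ as the monochromatic sets.

\subsection{Upper bound}

We use two known tools.
\begin{enumerate}
\item[(T1)] For each $B$ there is an $\eps>0$ such that, for $2\le r\le|Q|^\eps$, a point set $Q$ can be partitioned in $O(|Q|\log r)$ time into $O(r)$ subsets of size $\Theta(|Q|/r)$. Each subset is enclosed in a \emph{cell} of constant complexity, and any set of complexity $B$ splits $O(r^{1-\eps})$ cells. This is Matou\v sek's partition theorem~\cite{Mat} after linearization~\cite{AM}.
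\item[(T2)] For $r$ sets of constant complexity in a fixed dimension, one can build in $r^{O(1)}$ time a decomposition of space into regions that no set splits, with point location in $O(\log r)$ time~\cite{ChS}.
\end{enumerate}

Apply (T1) recursively, with $r$ a large constant $b$, to define a partition tree. The root has cell $\R^d$. A node with at most $n^{1-\delta}$ points is a leaf, where $\delta>0$ is a small constant. There are $O(n^\delta)$ nodes.

The tree is built lazily. We keep a \emph{frontier}, which initially holds the root. To \emph{open} an internal node, we replace it by its children. To open a leaf, we remove it and \emph{release} its points.

We find one facet in linear time and obtain the others by gift wrapping. Let $F$ be a known facet and $\rho$ one of its ridges. Let $\ell_0$ be an affine function that vanishes on $F$ and is positive on the rest of $S$. Let $\ell_1$ vanish on $\rho$ and be positive at the remaining vertex of $F$. For a set $X$, put
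\begin{align*}
\lambda(X)&=\inf\{\lambda:\ \ell_0\ge0\text{ and }\ell_1+\lambda\ell_0\ge0\text{ on }X\},\\
\key(X)&=\bigl(\lambda(X),\ \sup\{\ell_0(x):x\in\overline X,\ \ell_1(x)+\lambda(X)\ell_0(x)=0\}\bigr).
\end{align*}
Keys are compared lexicographically, and the second entry is $-\infty$ if $\lambda(X)$ is infinite.

The other facet at $\rho$ is $\conv(\rho\cup\{q\})$, where $q$ is the unique point of $S$ with the largest key. On that facet, $\ell_0$ is maximized only at $q$. Hence a set containing $q$ has key at least $\key(q)$, while a subset of a safe set has a strictly smaller key.

\begin{quote}
\texttt{wrap}$(F,\rho)$:\\
1.\ \ let $q'$ have the largest key among the released points and a fixed sample $R$\\
2.\ \ while some cell on the frontier has key greater than $\key(q')$ do\\
3.\ \ \qquad open a frontier node whose cell has the largest key\\
4.\ \ \qquad update $q'$ with any points just released\\
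5.\ \ return $q'$
\end{quote}

If $q'\ne q$, then $q$ belongs to a frontier node, so the loop continues. Thus the answer is correct. For the same reason, an opened cell always has key at least $\key(q)$. So \emph{no opened cell is contained in a safe set}.

\begin{theorem}\label{thm:hull-ub}
The algorithm can be implemented in $O(n(\HH_B(S)+1))$ expected time.
\end{theorem}
\begin{proof}
Let $S_l$ be a part of an optimal partition, contained in a safe set $\Sigma_l$. If a point of $S_l$ belongs to an opened node, then $\Sigma_l$ splits the cells of that node and of all its ancestors. At depth $j$, such nodes hold at most $O(b^{1-\eps})^j\cdot n\cdot O(1/b)^j\le n2^{-j}$ points. The total size of the opened nodes is therefore at most
\[
O(h\log n)+\sum_l\sum_j\min(|S_l|,n2^{-j})=O(n(\HH_B(S)+1)).
\]
This pays for opening them. A released point has been in $\Omega(\log n)$ opened nodes, so we may also spend $O(\log n)$ time on each released point. We may spend the same on each of the $O(h)$ calls to \texttt{wrap}.

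For each cell, the condition in line~2 describes a set of constant complexity in the space of triples $(\ell_0,\ell_1,q')$. By (T2), line~2 takes $O(\log n)$ time. After each opening we rebuild this structure, and we find the node in line~3 by a scan. These operations take $n^{O(\delta)}=O(n)$ time in total.

For line~1 we use conflict lists, in the manner of~\cite{ClS,Chan}. Let $R$ contain $d+1$ fixed points of $S$, and each other point independently with probability $1/\log n$. Compute $\conv R$ and its Dobkin--Kirkpatrick hierarchy~\cite{DK} in $O(n)$ expected time. Each facet of $\conv R$ keeps a list of the released points strictly outside it. When a point is released, we find one such facet in $O(\log n)$ time, and the others by graph search. Even if all points are released, the expected total length of the lists is $O(n)$~\cite{ClS}.

To answer line~1, rotate the hyperplane of $F$ about $\rho$ until it meets the sample point with the largest key. Every point with a larger key lies strictly outside the resulting hyperplane $H$. If $H\cap\conv R$ is not a facet, choose by a fixed rule a $(d-2)$-flat in $H$ that contains it. Rotate $H$ about this flat in both directions until it meets another sample point. A point outside $H$ is outside one of the two new hyperplanes. Continuing in this way, we reach at most four facets of $\conv R$, and we scan their lists. Each rotation takes $O(\log n)$ time with the hierarchy.

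To bound these lists, fix $(F,\rho)$, and reveal whether a point is in $R$ only when a rotating hyperplane first meets it. Each newly met point stops the rotation with probability at least $1/\log n$. So $O(\log n)$ points are met in expectation, and they include all points outside the final facets. The $O(h)$ possible pairs $(F,\rho)$ do not depend on $R$, and summing over them completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hull}]
The algorithm above is uniform in $B$. Interleave its executions for $B=2,3,\dots$, giving a $2^{-B}$ share of the steps to each, and stop when one finishes. For every $B$, the expected time is $O(n(\HH_B(S)+1))$, with a constant depending on $B$. Now apply Theorem~\ref{thm:hull-lb}.
\end{proof}

\section{Other Applications}\label{sec:other}

Consider the reporting framework of~\cite{ABC}. A fixed semialgebraic relation says which red points in $\R^d$ \emph{interact} with which blue points in $\R^{d'}$. Given $n$ colored points, we must list the $K$ interacting pairs.

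\begin{theorem}
If such a problem has an $O(n\log n+K)$-time algorithm, then it has one algorithm that runs in $O(\OPT_D(S)+K)$ time for every $D$ and $S$. The constant depends only on $D$ and the problem.
\end{theorem}
\begin{proof}
Fix the blue points and their positions, and label each $x\in\R^d$ by the set of blue points with which it interacts. The leaves are then uniform, so Theorem~\ref{thm:adt} applies to the red points. By symmetry it applies to the blue points. Hence $\OPT_D(S)=\Omega(n(\HH+1))$, where $\HH$ is the entropy of the union of the two optimal partitions for a suitable $B$.

For the upper bound we follow the pruning algorithm of~\cite{ABC}, with the cells of (T1). Run one round for each $r=2^{2^j}\le n^\delta$, in increasing order. If more than $\sqrt n$ red points remain, partition them into $O(r)$ cells. Each cell defines two sets in the blue space: the points that interact with all of the cell, and those that interact with none of it. Locate the remaining blue points among these sets by (T2), and group them by region. If the two sets of a cell cover all remaining blue points, report the pairs involving its red points and delete those points. Then do the same with the colors exchanged. After the last round, apply the given algorithm to what remains.

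Apart from output, a round costs $O(\log r)$ per remaining point, plus $r^{O(1)}$. A cell inside a monochromatic set is always deleted. So, ignoring $O(\sqrt n)$ points, at most $\min(|S_l|,O(n/r^\eps))$ points of each part $S_l$ survive the round. The total cost, including the last step, is
\[
O(n+K)+\sum_l\sum_jO(2^j)\min\bigl(|S_l|,\,n2^{-\eps2^j}\bigr)=O(n(\HH+1)+K).
\]
Finally, interleave over all $B$ as before.
\end{proof}

The hypothesis holds for all five reporting problems treated in~\cite{ABC}. These are off-line halfspace reporting and dominance reporting in 2-d and 3-d, and orthogonal segment intersection, bichromatic $L_\infty$-close pairs and off-line orthogonal range reporting in 2-d.

\section{Discussion}

Our convex hull algorithm uses predicates of higher degree than the trees against which it competes. We do not claim that degree-$D$ trees contain an instance-optimal member for each $D$. The constants are large, and we have not tried to extract them from the proof. The algorithm needs randomness only for line~1 of \texttt{wrap}, and a deterministic version would be welcome. The lower bounds use zero error in an essential way, since they examine one leaf at a time.

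For algebraic computation trees we have a lower bound on every instance, but no matching algorithm. Matching Theorem~\ref{thm:act} would seem to require testing many points against a planar curve of degree $r$ in $O(\log r)$ amortized operations per point. Whether this is possible is a question about multipoint evaluation, and we leave it open.

\end{document}
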